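\documentclass{amsart}
\usepackage{amssymb}

\def\Q{{\mathbf Q}}
\def\Z{{\mathbf Z}}
\def\R{{\mathbf R}}
\def\C{{\mathbf C}}
\def\F{{\mathbf F}}
\def\Qbar{\overline{\mathbf Q}}
\def\Zhat{\widehat{\mathbf Z}}
\def\Gal{\mathrm{Gal}}
\def\End{\mathrm{End}}
\def\Hom{\mathrm{Hom}}
\def\Aut{\mathrm{Aut}}
\def\GL{\mathrm{GL}}
\def\NS{\mathrm{NS}}
\def\Br{\mathrm{Br}}
\def\Cl{\mathrm{Cl}}
\def\KS{\mathrm{KS}}
\def\pr{\mathrm{pr}}
\def\ord{\mathrm{ord}}
\def\rk{\operatorname{rk}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\title[Polarizations on abelian surfaces and K3 surfaces]
{Polarizations on abelian surfaces and K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}

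Let $X$ be an abelian surface or a K3 surface over a number field $F$.
Write $\Delta(X)$ for the absolute value of the discriminant of the
Galois invariant part of the N\'eron--Severi lattice, and
$\beta(X)$ for the exponent of the image of $\Br(X)$ in $\Br(\bar X)$.
For an abelian variety $A$, write $h^+(A)$ for the larger of $1$ and the
stable Faltings height. The following two theorems are
proved in \S\ref{applsect}.

\begin{thm}
\label{thm1}
For every number field $F$ there is a constant $C_F$ such that every
abelian surface $A$ over $F$ has the following properties:
\begin{enumerate}
\item[(a)] $\Delta(A)\,\beta(A)^2\le C_F\,h^+(A)^2$;
\item[(b)] $A$ has an $F$-polarization $\phi_{\mathcal L}$ with
$\chi(\mathcal L)\le C_F\,h^+(A)^{2/\rho}$, where $\rho$ is the rank of
the Galois invariant part of $\NS(\bar A)$.
\end{enumerate}
\end{thm}

\begin{thm}
\label{thm2}
For every number field $F$ there is a constant $C_F$ with the following
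property. Suppose $(X,\xi)$ is a primitively polarized K3 surface of
degree $2d$ over $F$, $J$ is its Kuga--Satake variety, and $f$ is the
product of the norms of the primes of bad reduction of $(X,\xi)$. Then
$$\Delta(X)\,\beta(X)^2\le C_F\,\bigl(h^+(J)+\log (df)\bigr)^2 .$$
\end{thm}

For example, a smooth quartic surface over $\Q$ with integer
coefficients of absolute value at most $Y\ge2$ has
$\Delta(X)\ll(\log Y)^2$ and $\beta(X)\ll\log Y$
(Corollary \ref{quartic}).

Both theorems come from Theorem \ref{mainprop}, an inequality whose
constants are absolute. Its proof uses neither transcendence theory nor
the finiteness theorems of Faltings. We attach to $X$ a genus of
isogenous principally polarized abelian varieties. The Artin--Tate
formula and Siegel's mass formula show that, at a prime of norm $q$ small
compared with $\Delta(X)\beta(X)^2$, a proportion $\gg q^{-1/2}$ of them
acquire a new automorphism. The height limits how often this can happen.

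Silverberg and Zarhin \cite{SZ}, extending work of Howe \cite{Howe},
constructed for every $F$ and $r$ an isogeny class over $F$ in which every
polarization has Euler characteristic divisible by $r$. The dimension of
their examples grows with $r$, and the basic question left open is what
can happen in a fixed dimension. By Theorem \ref{thm1}b, a
two-dimensional example must have height $\gg_F\sqrt r$.

Bounds for the least degree of a polarization by a power of the height
are due to Masser and W\"ustholz \cite{MW} and, for all abelian
varieties, to Gaudron and R\'emond \cite{GR1,GR2}, who also bound Brauer
groups. The finiteness of $\beta(X)$ is due to Skorobogatov and Zarhin
\cite{SkZ}. The exponents in \cite{MW,GR1,GR2} grow with the dimension,
so they are very large for Kuga--Satake varieties. The exponent $2$ was
known for isogenies of elliptic curves \cite{Pellarin}, which
corresponds to $A=E\times E'$ with $E$ and $E'$ isogenous. As far as we
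know, it is new for general abelian surfaces and for K3 surfaces. See
Remark \ref{sharp} for a sense in which it is best possible.

Our results fall short of the expected answer, which is a bound
independent of the height (see \cite{OSZ} for the conjectures of Coleman,
Shafarevich and V\'arilly-Alvarado). Also, $C_F$ depends on $F$, whereas
the constants of \cite{GR1,GR2} depend only on its degree. For elliptic
curves, Turcas \cite{Turcas} deduces uniform bounds from the
Bombieri--Lang conjecture, and reports that Alp\"oge has announced a
proof of that conjecture. We do not use it.

Several ideas are borrowed. Embedding a varying lattice in a fixed
unimodular one is an analogue of Zarhin's trick \cite{Zarhin}; compare
\cite{MP,Charles1,OS}. That a large discriminant gives many
principally polarized varieties is the starting point of \cite{Turcas}.
Heights are compared with the primes at which new endomorphisms appear in
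\cite{Charles2,SSTT}, there in order to produce such primes.

\section{Notation}
\label{notation}

Number fields lie in $\Qbar\subset\C$, and $G_F=\Gal(\Qbar/F)$. The norm
of a prime $v$ is $q_v$. The constants $c_1,c_2,\dots$ are positive and
absolute, as are those implied by $\ll$ and $\gg$ without a subscript.
The dual of an abelian variety $A$ is $A^*$. The stable Faltings height
$h$ is additive on products, changes by at most $\frac12\log\deg\theta$
under an isogeny $\theta$, and satisfies $h(A^*)=h(A)$
(see \cite{Faltings,Raynaud}).

A lattice $M$ carries a non-degenerate rational quadratic form $Q$,
with bilinear form $[x,y]=Q(x+y)-Q(x)-Q(y)$. It is even if
$Q(M)\subseteq\Z$. Its dual is $M^*$, and $\det M$ is the absolute value
of the Gram determinant of $[\;,\,]$. For even $M$, let $\Cl(M)$ be the
Clifford algebra, in which $x^2=Q(x)$ for $x\in M$.

Throughout, $X$ is an abelian surface or a K3 surface over a number
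field $F$, and $\bar X=X\times_F\Qbar$. Let
$$H=H^2(X(\C),\Z(1)),\qquad Q(x)=-\tfrac12\,x\cdot x .$$
This is an even unimodular lattice of signature $(3,3)$ or $(19,3)$, and
$G_F$ acts on $H\otimes\Zhat$ by isometries. Let $\Pi\subset H\otimes\R$
be the negative definite plane underlying $H^{2,0}\oplus H^{0,2}$.
Then $\NS(\bar X)=H\cap\Pi^\perp$. Put
$$N=\NS(\bar X)^{G_F},\qquad T=H\cap N^\perp .$$
The sublattice $N$ is primitive and contains an ample class. Hence
$\det T=\det N=\Delta(X)$, and $T$ has signature $(b-2,2)$ with
$b\le21$.

In the abelian case let $P=H$ and $d=1$. In the K3 case fix a primitive
ample class $\xi\in N$, let $2d=\xi\cdot\xi$, and let
$P=H\cap\xi^\perp$.

\section{Algebra}
\label{algsect}

\begin{lem}
\label{froblem}
Suppose $M\subseteq M^*$ is a $\Z_\ell$-lattice in a quadratic
$\Q_\ell$-space $V$, and $\varphi$ is an isometry of $V$ with
$(\varphi-1)M^*\subseteq M$. Suppose $V_1=\ker(\varphi-1)$ is
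non-degenerate, and let $V_2=V_1^\perp$. Then
$$\ord_\ell\det(M^*\cap V_1)\le
\ord_\ell\det(1-\varphi\mid V_2)-\ord_\ell\det M.$$
\end{lem}

\begin{proof}
Let $\pr_i$ be the projection to $V_i$, and let $M_2=M\cap V_2$. Up to
units, $\det M=\det M_2\cdot\det\pr_1(M)$. The dual of $\pr_1(M)$ is
$M^*\cap V_1$, so the left side is
$\ord_\ell\det M_2-\ord_\ell\det M$. The dual of $M_2$ is
$M_2^*=\pr_2(M^*)$, and
$$(\varphi-1)M_2^*=(\varphi-1)M^*\subseteq M_2\subseteq M_2^* .$$
Therefore $[M_2^*:M_2]$ divides $\det(1-\varphi\mid V_2)$.
\end{proof}

\begin{lem}
\label{masslem}
Suppose $M$ is an even lattice of signature $(b-2,2)$ with $b\le21$, and
let $D=\det M$. There are finitely many positive definite even lattices
$K_i$ of rank $52-b$, isomorphisms $\gamma_i:M^*/M\to K_i^*/K_i$ with
$Q\circ\gamma_i=-Q$ in $\Q/\Z$, and positive numbers $w_i$ with sum $1$,
such that
$$\sum_i w_i\,\#\{y\in\gamma_i(\mu)\mid Q(y)=m\}\ \ge\ c_1D^{-1/2}$$
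for every $\mu\in M^*/M$ and every rational $m\ge1/2$ with
$m+Q(\mu)=0$ in $\Q/\Z$.
\end{lem}

\begin{proof}
The finite quadratic form $(M^*/M,-Q)$ has signature $4-b$ modulo $8$, and
$M^*/M$ is generated by $b<44-b$ elements. By Corollary 1.10.2 of
\cite{Nikulin}, it is the discriminant form of a positive definite even
lattice $K'$ of rank $44-b$. Let $K=K'\oplus E_8$, let $k=52-b$, and let
$\gamma:M^*/M\to K^*/K$ be the resulting isomorphism.

Let $\mathrm O$ be the orthogonal group of $K\otimes\Q$. Let
$U\subset \mathrm O(\mathbf A_f)$ consist of the elements that preserve
$K\otimes\Zhat$ and act trivially on $K^*/K$. Take
$(K_i,\gamma_i)=(g_iK,g_i\gamma)$, where the $g_i$ represent the finite
set $\mathrm O(\Q)\backslash \mathrm O(\mathbf A_f)/U$. Let $w_i$ be
the measure of the $i$th double coset for the invariant probability
measure. By Siegel's formula, in the form that allows congruence
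conditions \cite{Weil}, the sum in the lemma equals
$$\frac{(2\pi)^{k/2}m^{k/2-1}}{\Gamma(k/2)\sqrt D}\prod_\ell\alpha_\ell ,$$
where, for a fixed $y_0\in\gamma(\mu)\cap K'^*$,
$$\alpha_\ell=\lim_{a\to\infty}\ell^{a(1-k)}\,
\#\{x\in K/\ell^aK\mid Q(x+y_0)-m\in\ell^a\Z\}.$$

The form on $E_8\otimes\Z_\ell$ is $x_1x_2+x_3x_4+x_5x_6+x_7x_8$.
By orthogonality of characters, the number of times it takes a given
value $z$ modulo $\ell^a$ is
$$\ell^{7a}\sum_{j=0}^a\ell^{-4j}
\sum_{u\in(\Z/\ell^j\Z)^\times}e^{2\pi iuz/\ell^j}
\ \ge\ \ell^{7a}\Bigl(1-\sum_{j\ge1}\ell^{-3j}\Bigr)
\ \ge\ \ell^{7a}(1-\ell^{-2}).$$
Summing over the $K'$-component of $x$ gives
$\alpha_\ell\ge1-\ell^{-2}$. Thus $\prod\alpha_\ell\ge6/\pi^2$.
\end{proof}

Let $\varepsilon=(\#\GL_{20}(\F_3))^{-2}$.

\begin{lem}
\label{Mlem}
Suppose the class of $t\in H\otimes\Q$ in $H\otimes\Q/\Z$ is
$G_F$-invariant. Let $n$ be its order in $(H/N)\otimes\Q/\Z$, and let
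$$M=\{x\in T\mid [x,t]\in\Z\}.$$
Then:
\begin{enumerate}
\item[(i)] $\det M=\Delta(X)n^2$;
\item[(ii)] $(\sigma-1)(M^*\otimes\Zhat)\subseteq M\otimes\Zhat$ for all
$\sigma\in G_F$;
\item[(iii)] every non-zero $\delta\in M^*\cap\Pi^\perp$ satisfies
$Q(\delta)\ge\varepsilon$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $H$ is unimodular, the projection $\pr$ to $T\otimes\Q$ identifies
$H/N$ with $T^*$. We have $M^*=\pr(H+\Z t)$, which contains $T^*$ with
index $n$. This gives (i).

Let $z\in H\cup\{t\}$, and let $u=(\sigma-1)\pr(z)=(\sigma-1)z$. Then
$u$ lies in $H\otimes\Zhat$ and is orthogonal to $N$, so
$u\in T\otimes\Zhat$. If $z\in H$, then
$[u,t]=[z,(\sigma^{-1}-1)t]\in\Zhat$. If $z=t$, then $Q(t+u)=Q(t)$, so
$[u,t]=-Q(u)\in\Zhat$. This gives (ii).

In (iii) we have $\delta\in\NS(\bar X)\otimes\Q$. The image $G$ of $G_F$
in $\Aut(\NS(\bar X))$ is finite, so it embeds in $\GL_{20}(\F_3)$.
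The sum $\sum_{\sigma\in G}\sigma\delta$ lies in both $N\otimes\Q$ and
$T\otimes\Q$, and is therefore zero. By (ii),
$\#G\cdot\delta=\sum_{\sigma\in G}(1-\sigma)\delta\in M$. On
$M\cap\Pi^\perp$ the form $Q$ is integral and positive definite, so
$Q(\delta)\ge(\#G)^{-2}$.
\end{proof}

\section{Kuga--Satake varieties}
\label{KSsect}

Fix an orientation of $\Pi$ and an oriented orthogonal basis $u_1,u_2$
with $Q(u_1)=Q(u_2)=-1$. (The orientation is specified in Propositions
\ref{abprop} and \ref{K3prop}.) If $L$ is an even lattice with
$\Pi\subset L\otimes\R$, let $\KS(L)$ be the complex torus
$(\Cl(L)\otimes\R)/\Cl(L)$, whose complex structure is left
multiplication by $u_1u_2$. Left multiplication by $y\in L$ is an
endomorphism of $\KS(L)$ exactly when $y$ is orthogonal to $\Pi$. The
Kuga--Satake variety of $X$ is $J=\KS(P)$.

\begin{lem}
\label{KSlem}
Suppose $M$ is as in Lemma \ref{Mlem}, $D=\det M$, and $(K,\gamma)$ is
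one of the pairs in Lemma \ref{masslem}. Let
$$L=\{x+y\in M^*\oplus K^*\mid y\in\gamma(x+M)\},\qquad B=\KS(L).$$
Then:
\begin{enumerate}
\item[(i)] $B$ has dimension $2^{51}$ and carries a principal
polarization, whose Riemann form on $\Cl(L)\otimes\Z_\ell$ is preserved
by left multiplication by every $r\in L\otimes\Z_\ell$ with $Q(r)=1$;
\item[(ii)] for $s=2^{52-\rk P}$ there is an isogeny $\theta:J^s\to B$
which is $\Cl(M)$-linear on homology and whose degree divides
$(2dD)^{c_2}$, where $c_2$ is an integer.
\end{enumerate}
\end{lem}

\begin{proof}
The lattice $L$ is even and unimodular of signature $(50,2)$. It
contains the sum of two hyperbolic planes, and hence orthogonal vectors
$e_1,e_2$ with $Q(e_1)=Q(e_2)=-1$. Let $x\mapsto x^\iota$ be the
anti-involution of $\Cl(L)$ that fixes $L$. For a suitable sign,
$$\psi(x,x')=\pm\mathrm{Trd}(x\,e_1e_2\,x'^\iota)$$
is a Riemann form on $B$; this is the usual Kuga--Satake polarization
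(see \cite{Huybrechts}, Ch.~4). It is perfect because $\Cl(L)$ is an
Azumaya algebra over $\Z$ and $e_1e_2$ is a unit. Moreover
$\psi(rx,rx')=Q(r)\psi(x,x')$. This proves (i).

Let $M'=N\cap P$. Then $\det M'$ divides $2d\Delta(X)$, so the index $a$
of $M\oplus M'$ in $P$ divides $2dD$. The algebras $\Cl(M\oplus M')$ and
$\Cl(M\oplus K)$ are free left $\Cl(M)$-modules, of ranks
$2^{\rk P-b}$ and $2^{52-b}$. We obtain $\Cl(M)$-linear injections
$$\Cl(P)^s\xrightarrow{\ a^{22}\ }\Cl(M\oplus M')^s\cong\Cl(M\oplus K)
\subseteq\Cl(L).$$
The cokernel of the composite is killed by $a^{22}D^{52}$. Since
$u_1u_2\in\Cl(M)\otimes\R$, the composite respects the complex
structures, and (ii) follows.
\end{proof}

We will see that $J$ is an abelian variety over $\Qbar$. The same is then
true of $B$. If $\bar v$ is a place of $\Qbar$ of good reduction, we write
$J_{\bar v}$ and $B_{\bar v}$ for the reductions. For $\ell$ different
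from the residue characteristic, we use $\bar v$ to identify $\ell$-adic
Tate modules and cohomology groups with those of the reductions.
Let $e_0=\#\GL_4(\F_3)$.

\begin{defn}
\label{adm}
A prime $v$ of $F$, of residue characteristic $p\ge5$, is
{\em admissible} if the following hold for every place $\bar v$ of
$\Qbar$ above $v$.
\begin{enumerate}
\item[(a)] Over a finite totally ramified extension of $F_v$, the surface
$X$ has good reduction $X_v$, an abelian or K3 surface over $\F_{q_v}$.
\item[(b)] The variety $J$ has a model with good reduction over the fixed
field of an open subgroup of index at most $e_0$ in the inertia group
of $\bar v$ over $F$.
\item[(c)] For each $\delta\in\NS(\bar X_v)$ orthogonal to $N$, some
element of $\End(J_{\bar v})\otimes\Z_{(p)}$ acts on
$T_\ell(J)=\Cl(P)\otimes\Z_\ell$ as left multiplication by $\delta$, for
all $\ell\ne p$.
\end{enumerate}
\end{defn}

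The first assertion of the next result is essentially due to Morrison
\cite{Morrison}.

\begin{prop}
\label{abprop}
Suppose $X=A$ is an abelian surface. For one of the orientations of
$\Pi$ we have $J\cong(A\times A^*)^8$, and every prime
$v\nmid6\Delta(A)$ of potentially good reduction is admissible.
\end{prop}

\begin{proof}
A class $x\in H$ is an alternating form on $H_1(A,\Z)$, and so defines
$\phi_x:H_1(A,\Z)\to H_1(A^*,\Z)$. Up to sign, $Q(x)$ is the Pfaffian of
this form. The Pfaffian adjugate of an alternating $4\times4$ matrix
gives a map $x^\sharp:H_1(A^*,\Z)\to H_1(A,\Z)$, linear in $x$, with
$x^\sharp\phi_x=Q(x)$ and $\phi_xx^\sharp=Q(x)$. These maps make
$S=H_1(A\times A^*,\Z)$ a $\Cl(H)$-module. Since $H$ is a sum of three
hyperbolic planes, $\Cl(H)\cong\mathrm M_8(\Z)$. Hence
$\Cl(H)\cong S^8$ as left modules. The complex structure of
$A\times A^*$ commutes with $\Pi^\perp$ and anticommutes with $\Pi$, and
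so does $u_1u_2$. Their ratio is central in $\mathrm M_8(\R)$, and both
have square $-1$. They therefore agree for one of the orientations.

Now let $v$ be as in the statement. Conditions (a) and (b) follow from
\S2 of \cite{ST}: good reduction is attained over a totally ramified
extension of $F_v$, and also over $F_v(A[3])$. Since
$p\nmid2\Delta(A)$, there is an $\eta\in N$ with $p\nmid Q(\eta)$.
Then $\phi_\eta$ comes from an isogeny of degree prime to $p$. If
$\delta\in\NS(\bar X_v)$, then $\phi_\delta$ comes from a homomorphism
$A_{\bar v}\to A^*_{\bar v}$. Polarizing the identity
$x^\sharp\phi_x=Q(x)$ gives
$$\delta^\sharp=\bigl([\delta,\eta]-Q(\eta)\phi_\eta^{-1}\phi_\delta\bigr)
\phi_\eta^{-1}\in\Hom(A^*_{\bar v},A_{\bar v})\otimes\Z_{(p)} ,$$
and we have (c).
\end{proof}

For K3 surfaces we quote the integral Kuga--Satake construction.

\begin{prop}[see \cite{MP}]
\label{K3prop}
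Suppose $X$ is a K3 surface, and give $\Pi$ the orientation of the
usual Kuga--Satake construction. Then $J$ is an abelian variety over
$\Qbar$, and every prime $v\nmid6d$ at which $(X,\xi)$ has good reduction
as a polarized K3 surface is admissible.
\end{prop}

\begin{proof}
Madapusi Pera \cite{MP} extends the Kuga--Satake construction to an
abelian scheme on a finite \'etale cover of the moduli stack of
primitively polarized K3 surfaces of degree $2d$ over $\Z_{(p)}$. The
embedding of primitive $\ell$-adic cohomology in the endomorphisms of the
Tate module, given over $\C$ by left multiplication, extends with it. At
each geometric point, this embedding carries the divisor classes
orthogonal to $\xi$ to endomorphisms of the fiber, independently of
$\ell$ (Theorem~3 of \cite{MP} and its proof). A model of $(X,\xi)$ over
the strict henselization at $\bar v$ lifts to the cover. This gives (b),
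with index $1$, and (c).
\end{proof}

\section{A general method}
\label{methodsect}

In this section, automorphisms of a polarized abelian variety are taken
over an algebraically closed field and preserve the polarization.
They need not preserve a level structure. In dimension $g$ and
characteristic different from $3$ they act faithfully on the
$3$-torsion, so there are at most $\#\GL_{2g}(\F_3)$ of them.

\begin{lem}
\label{autlem}
Suppose $B$ is a principally polarized abelian variety of dimension $g$
with a full level $3$ structure over a number field $E$. Let $\Sigma$ be
the set of primes $w\nmid3$ of $E$ at which either $B$ has bad reduction,
or the reduction has more automorphisms than $B$. Then
$$\sum_{w\in\Sigma}\log q_w\ll_g[E:\Q]\,h^+(B).$$
\end{lem}

\begin{proof}
Let $\mathcal A$ be the fine moduli scheme over $\Z[1/3]$, and fix a
projective embedding of its minimal compactification
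$\overline{\mathcal A}$ (\cite{FC}, Ch.~V). The Weil height of the point
$x\in\mathcal A(E)$ defined by $B$ is $\ll_gh^+(B)$
(\cite{Faltings}, \S3; \cite{FC}, Ch.~V, \S4).

The automorphism scheme of the universal polarized abelian scheme is
finite and unramified over $\mathcal A$. So the points with more than $j$
automorphisms, together with the boundary, form a closed subset $Z_j$ of
$\overline{\mathcal A}$. For each of the finitely many relevant $j$, fix
homogeneous integral equations for $Z_j$. Take $j=\#\Aut(B)$. Then
$x\notin Z_j$, so one of these equations, say $\Phi$, does not vanish at
$x=(x_0:\cdots:x_m)$. For $w\in\Sigma$ the reduction of $x$ lies in $Z_j$,
so
$$\ord_w\Phi(x)-\deg\Phi\cdot\min_i\ord_wx_i\ge1.$$
The left side is non-negative at all other primes. The product formula
now bounds $\sum_{w\in\Sigma}\log q_w$ by $[E:\Q]$ times a fixed linear
function of the Weil height of $x$.
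\end{proof}

Suppose $v$ is admissible, and fix $\bar v$. Write $q=q_v$, and write
$\NS(X_v)$ for the Frobenius invariant part of $\NS(\bar X_v)$. It
contains $N$. By Definition \ref{adm}a, the Frobenius of $X_v$ acts on
$H\otimes\Z_\ell$, for $\ell\ne p$, through an element $\varphi\in G_F$.
The Tate conjecture holds for $X_v$ (\cite{Tate1} and Theorem~1 of
\cite{MP}), so
\begin{equation}
\label{tate}
\NS(X_v)\otimes\Z_\ell=(H\otimes\Z_\ell)^{\varphi}\qquad(\ell\ne p).
\end{equation}
Let $R=\prod(1-\alpha)$, the product over the eigenvalues $\alpha\ne1$ of
$\varphi$. These have absolute value $1$, so $|R|\le2^{21}$. Since $p$ is
odd, \eqref{tate} implies the Artin--Tate formula, including its
$p$-part \cite{Tate2,Milne}. For both kinds of surface, the
N\'eron--Severi group is torsion-free and
$\chi(\mathcal O)-1+\dim\mathrm{Pic}^0=1$. The formula therefore reads
\begin{equation}
\label{AT}
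qR=\#\Br(X_v)\cdot\det\NS(X_v).
\end{equation}

\begin{lem}
\label{shortlem}
Suppose $M$ is as in Lemma \ref{Mlem}, $D=\det M$, and $v\nmid D$ is
admissible. Let $W$ be the orthogonal complement of $N$ in
$\NS(X_v)\otimes\Q$, and let
$$\Lambda=\{\delta\in W\cap(\NS(X_v)\otimes\Z_{(p)})\mid
\delta\in M^*\otimes\Z_\ell\text{ for all }\ell\ne p\}.$$
If $q\le c_3D$, then
$$\#\{\delta\in\Lambda\mid0<Q(\delta)<\varepsilon\}\ \ge\ c_4\sqrt{D/q}.$$
\end{lem}

\begin{proof}
By the Hodge index theorem, $Q$ is positive definite on $W$. By
\eqref{tate}, $\Lambda$ is a lattice of full rank in $W$, and
$\Lambda\otimes\Z_\ell=(M^*\otimes\Z_\ell)^\varphi$ for $\ell\ne p$.
Lemmas \ref{Mlem}ii and \ref{froblem} give
$$\ord_\ell\det\Lambda\le\ord_\ell(qR/D)$$
for $\ell\ne p$. Since $p\nmid D$, the lattice $N\otimes\Z_p$ is
unimodular, and
$\NS(X_v)\otimes\Z_p=(N\oplus\Lambda)\otimes\Z_p$. By \eqref{AT}, the
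inequality also holds for $\ell=p$. Hence
$$\det\Lambda\le qR/D\le2^{21}q/D .$$

Let $\mathcal B\subset W\otimes\R$ be the ball $Q<\varepsilon$. Some
translate of $\frac12\mathcal B$ contains at least
$\mathrm{vol}(\frac12\mathcal B)/\sqrt{\det\Lambda}$ points of $\Lambda$.
Subtracting one of them from the others, we find as many in
$\mathcal B$. Since $\dim W\le21$, this gives
$\#(\Lambda\cap\mathcal B)\ge2c_4\sqrt{D/q}$ for an absolute constant
$c_4$. (This includes the case $W=0$, where $\det\Lambda=1$.)
Take $c_3=c_4^2$ and discard the zero vector.
\end{proof}

\begin{thm}
\label{mainprop}
Suppose $n$ is the order in $(H/N)\otimes\Q/\Z$ of a $G_F$-invariant
element of $H\otimes\Q/\Z$, and let $D=\Delta(X)n^2$. Let $\mathcal V$ be
the set of admissible primes $v\nmid dD$ of $F$ with $q_v\le c_3D$. Then
$$\sum_{v\in\mathcal V}\frac{\log q_v}{\sqrt{q_v}}\ \ll\
[F:\Q]\bigl(h^+(J)+\log(dD)\bigr).$$
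\end{thm}

\begin{proof}
Take $M$ from Lemma \ref{Mlem} and $(K_i,\gamma_i,w_i)$ from Lemma
\ref{masslem}. Let $L_i$, $B_i$ and $\theta_i:J^s\to B_i$ be given by
Lemma \ref{KSlem}. Then
\begin{equation}
\label{height}
h^+(B_i)\ll h^+(J)+\log(dD).
\end{equation}
Choose a level $3$ structure on $B_i$, and let $F_i$ be the field
generated over $F$ by the resulting moduli point. Thus $B_i$, with its
polarization and level structure, has a model over $F_i$.

Let $v\in\mathcal V$, and let $\bar v$ lie above $v$. The group in
Definition \ref{adm}b acts trivially on the prime-to-$p$ torsion of the
given model of $J$. Since $p\nmid\deg\theta_i$, the variety
$B_i=J^s/\ker\theta_i$ has a model with good reduction over the same
fixed field. The group acts trivially on the Tate modules of this model
and of its dual, so the polarization and level structure are also defined
there. Therefore $B_i$ has good reduction at $\bar v$, and the
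ramification indices of $F_i/F$ above $v$ are at most $e_0$.

Next we produce automorphisms of $B_{i,\bar v}$. Let $\Lambda$ be as in
Lemma \ref{shortlem}, and suppose $\delta\in\Lambda$ satisfies
$0<Q(\delta)<\varepsilon$. The images of $\delta$ in the groups
$(M^*/M)\otimes\Z_\ell$ for $\ell\mid D$ define a class
$\mu\in M^*/M$. Checking at each prime, we see that
$Q(\mu)=Q(\delta)$ in $\Q/\Z$. Suppose that
\begin{equation}
\label{pair}
y\in\gamma_i(\mu),\qquad Q(y)=1-Q(\delta),
\end{equation}
and put $r=\delta+y$. Then $Q(r)=1$, and $r\in L_i\otimes\Z_\ell$ for all
$\ell\ne p$.

Left multiplication by $y$ belongs to $\End(B_i)\otimes\Z[1/D]$, since
$y$ is orthogonal to $\Pi$. Left multiplication by $\delta$ is induced by
an element of $\End(B_{i,\bar v})\otimes\Z_{(p)}$, by Definition
\ref{adm}c and the $\Cl(M)$-linearity of $\theta_i$. So left
multiplication by $r$ is induced by an element of
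$\End(B_{i,\bar v})\otimes\Z_{(p)}$. This element preserves
$T_\ell(B_i)$ for every $\ell\ne p$, and is therefore an endomorphism.
Its square is $1$, and by Lemma \ref{KSlem}i it preserves the
polarization. Evaluating at $1\in\Cl(L_i)$ shows that distinct pairs
$(\delta,y)$ give distinct automorphisms.

None of these automorphisms lifts to $B_i$. Indeed, a lift would preserve
$\Cl(L_i)$ and commute with $u_1u_2$. Evaluating at $1$ would then give
$r\in L_i\cap\Pi^\perp$. Thus $\delta\in M^*\cap\Pi^\perp$, contrary to
Lemma \ref{Mlem}iii.

Let $a_i(\bar v)$ be the number of pairs $(\delta,y)$ with
$\delta\in\Lambda$, $0<Q(\delta)<\varepsilon$ and \eqref{pair}. By Lemmas
\ref{shortlem} and \ref{masslem},
$$\sum_iw_i\,a_i(\bar v)\ \ge\ c_4\sqrt{D/q_v}\cdot c_1D^{-1/2}
\ =\ c_1c_4\,q_v^{-1/2}.$$
Let $\Omega_{v,i}$ be the set of places $\bar v$ above $v$ for which
$B_{i,\bar v}$ has more automorphisms than $B_i$. The numbers
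$a_i(\bar v)$ are bounded by an absolute constant, since
$\dim B_i=2^{51}$. They vanish for $\bar v\notin\Omega_{v,i}$, since
reduction of automorphisms is injective. Integrating against the
$G_F$-invariant probability measure $\nu_v$ on the places above $v$, we
obtain
\begin{equation}
\label{lower}
\sum_iw_i\,\nu_v(\Omega_{v,i})\gg q_v^{-1/2}.
\end{equation}

Whether $\bar v\in\Omega_{v,i}$ depends only on the prime $w$ of $F_i$
below $\bar v$. The places above $w$ have measure
$$\frac{[F_{i,w}:F_v]}{[F_i:F]}\le
\frac{e_0\log q_w}{[F_i:F]\log q_v}.$$
Lemma \ref{autlem}, applied to $B_i$ over $F_i$, therefore gives
$$\sum_{v\in\mathcal V}\nu_v(\Omega_{v,i})\log q_v\ll[F:\Q]\,h^+(B_i).$$
Multiply by $w_i$, sum over $i$, and use \eqref{lower} and
\eqref{height}.
\end{proof}

\section{Applications}
\label{applsect}

Put $\mathcal H(X)=h^+(X)$ if $X$ is an abelian surface. If $X$ is a K3
surface, put $\mathcal H(X)=h^+(J)+\log(df)$, with $f$ as in Theorem
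\ref{thm2}.

\begin{thm}
\label{applthm}
Suppose $n$ and $D=\Delta(X)n^2$ are as in Theorem \ref{mainprop}. Then:
\begin{enumerate}
\item[(a)] summing over all primes $v$ of $F$ with $q_v\le c_3D$, we have
$$\sum\frac{\log q_v}{\sqrt{q_v}}\ll
[F:\Q]\bigl(\mathcal H(X)+\log D\bigr);$$
\item[(b)] $D\ll_F\mathcal H(X)^2$.
\end{enumerate}
\end{thm}

\begin{proof}
In the abelian case $h(J)=16\,h(X)$. So for (a) it is enough to bound
$\sum\log q_v$ over the primes omitted in Theorem \ref{mainprop}.
Those dividing $6dD$ contribute at most $[F:\Q]\log(6dD)$. For a K3
surface the others contribute at most $\log f$, by Proposition
\ref{K3prop}. For an abelian surface $A$, Proposition \ref{abprop}
shows that the reduction at the others is not potentially good. The
variety $(A\times A^*)^4$ has height $8\,h(A)$ and a principal
polarization over $F$ \cite{Zarhin}, and it acquires a level $3$
structure over an extension of degree at most $e_0^2$. By Lemma
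\ref{autlem}, these primes contribute $\ll[F:\Q]h^+(A)$. This proves (a).

By the prime ideal theorem, the sum in (a) is $\gg\sqrt D$ once $D$
exceeds a bound depending only on $F$. Part (b) follows.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm1} and \ref{thm2}]
By the Kummer sequence, an element of $\Br(X)$ lifts to
$H^2(X,\boldsymbol\mu_m)$ for some $m$. Its image in
$\Br(\bar X)=(H/\NS(\bar X))\otimes\Q/\Z$ therefore comes from a
$G_F$-invariant element of $H\otimes\Q/\Z$. The order of that image
divides the corresponding $n$. Now Theorem \ref{applthm}b yields Theorems
\ref{thm1}a and \ref{thm2}.

The lattice $N$ contains a class $x$ with
$0<x\cdot x\ll\Delta(A)^{1/\rho}$. This is clear for $\rho=1$, and for
$2\le\rho\le4$ it is Blaney's theorem on positive values of indefinite
forms \cite{Blaney}. On an abelian surface, one of $\pm x$ is then the
class of an ample sheaf $\mathcal L$. The map $\phi_{\mathcal L}$ is
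defined over $F$, and $\chi(\mathcal L)=x\cdot x/2$. This gives
Theorem \ref{thm1}b.
\end{proof}

\begin{cor}
\label{freymazur}
Suppose $E$ and $E'$ are elliptic curves over $F$ that are not isogenous
over $\Qbar$. If the $G_F$-modules $E[n]$ and $E'[n]$ are isomorphic,
then $n\ll_Fh^+(E)+h^+(E')$.
\end{cor}

\begin{proof}
For $X=E\times E'$ we have
$H=N\oplus\Hom(H_1(E,\Z),H_1(E',\Z))$. The isomorphism defines a
$G_F$-invariant element of $H\otimes\Q/\Z$ whose order in
$(H/N)\otimes\Q/\Z$ is $n$. Apply Theorem \ref{applthm}b.
\end{proof}

\begin{cor}
\label{quartic}
Suppose $X\subset\mathbf P^3_\Q$ is a smooth quartic surface whose
equation has integer coefficients of absolute value at most $Y$, where
$Y\ge2$. Then $\Delta(X)\beta(X)^2\ll(\log Y)^2$.
\end{cor}

\begin{proof}
Here $d=2$. The odd primes of bad reduction divide the resultant of the
partial derivatives of the equation, so $\log f\ll\log Y$. The
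Kuga--Satake varieties form an abelian scheme over a fixed finite cover
of the space of smooth quartics, so $h^+(J)\ll\log Y$ by the comparison
of Faltings and Weil heights. Apply Theorem \ref{thm2}.
\end{proof}

\begin{rem}
\label{sharp}
Let $d_F$ be the absolute discriminant of $F$. Under the Riemann
hypothesis for $\zeta_F$, the effective prime ideal theorem \cite{LO}
and Theorem \ref{applthm}a give, for every $\kappa>0$,
$$\Delta(X)\beta(X)^2\ll_\kappa
\bigl([F:\Q]\,\mathcal H(X)+\log d_F\bigr)^{2+\kappa}.$$
In a bound of this shape, $2$ cannot be replaced by a smaller number.
Take an elliptic curve $E$ with complex multiplication by the maximal
order of discriminant $-m$, over the Hilbert class field $F$. Then
$\Delta(E\times E)=m$, while $[F:\Q]$ and $\log d_F$ are
$\ll_\kappa m^{1/2+\kappa}$. Also $h^+(E)\ll_\kappa m^\kappa$, by the
Chowla--Selberg formula and Siegel's theorem.
\end{rem}

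\end{document}
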